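# Optimal Stopping in Almost Polynomial Time: A Bias and Complexity Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal stopping is the standard model for pricing American options and for deciding when to end a sequential experiment. When the state is high-dimensional or path-dependent, the process is often available only through a simulator. The best general guarantee we know of estimates the value of a $T$-period problem to accuracy $\varepsilon$ from $T^{O(1/\varepsilon)}\exp(O(\varepsilon^{-2}))$ simulations. We show that the exponential dependence on $1/\varepsilon$ is unnecessary: $T^2(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$ simulations suffice, with no assumption on the state space or the dynamics. We treat a simulated path as a contaminated version of the true model and subtract the first-order effect of the contamination. The remaining bias is the value of another stopping problem, so the correction can be repeated, and successive errors multiply. We then show that the horizon of any stopping problem can be shortened to $O(\varepsilon^{-3})$. Alternating these two steps gives the bound, together with an $\varepsilon$-optimal stopping rule.

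## 1 Introduction

Many decisions in finance and operations come down to choosing when to act. If the relevant state is a long history or a large vector of prices, dynamic programming is out of reach and one turns to simulation. Regression methods (Longstaff & Schwartz, 2001; Tsitsiklis & Van Roy, 2001) are fast, but their accuracy depends on a choice of basis functions. Nested simulation needs no such choice, but its cost is exponential in the horizon $T$ (Broadie & Glasserman, 1997).

Chen & Goldberg (2018) showed that polynomial dependence on $T$ is possible at any fixed accuracy. They expand the optimal value in a series whose first $k$ terms need $k$ nested simulations and leave an error of order $1/k$. The resulting cost is $T^{O(1/\varepsilon)}\exp(O(\varepsilon^{-2}))$. To our knowledge, it has remained open whether a cost exponential in a power of $1/\varepsilon$ can be avoided while keeping the dependence on $T$ polynomial.

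In this paper we show that it can. Our estimator has cost

$$T^2\,(1/\varepsilon)^{O(\log\log(1/\varepsilon))}.$$

We do not obtain a fully polynomial bound, because of the factor $\log\log(1/\varepsilon)$ in the exponent.

Our correction resembles an idea of Liao et al. (2025), who study interference between auction markets. They regard the observed market as a contaminated copy of the market of interest, compute the first-order effect of the contamination, and subtract an estimate of it. Two difficulties arise for such a correction in stopping. First, a simulated path is a complete contamination of the model, so one correction does not make the bias small. Second, each further correction requires estimates at every date along a path, which multiplies the cost by a power of the horizon.

**Contributions:**

1. We describe simulation bias as contamination of the transition kernel, and identify the corrected problem (Sec. 3).
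2. We prove that each correction shrinks the worst-case bias by a factor $3/4$, whatever the horizon, and that the errors of successive estimators multiply (Secs. 4.1 and 4.2).
3. We show that, at accuracy $\delta$, any stopping problem can be replaced by one with horizon $O(\delta^{-3})$ (Sec. 4.3).
4. We combine these steps into an almost polynomial estimator and stopping rule (Sec. 4.4).

### 1.1 Simulation-Based Stopping in Practice

The states $X_0,\dots,X_T$, with $T\ge1$, form a Markov chain on an arbitrary measurable space. A state records the date and may record the whole history, so path-dependent problems are included. Stopping in state $x$ pays $z(x)\in[0,1]$. We write $V(x)$ for the largest expected payoff from $x$ among rules that stop by date $T$.

A call to the simulator at $x$ reveals $z(x)$ and draws a next state. The simulator can be restarted from the initial state or from any state it has produced, and nothing else is known about the process. This is the access used by nested Monte Carlo methods. A simulator that returns whole conditional paths is equivalent up to a factor $T$. Earlier work is discussed further in App. C.

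## 2 Review of Optimal Stopping Theory

**Notation.** Logarithms are to base two, and $C$ denotes an absolute constant that may change between occurrences. For a sub-Markov kernel $P$ on a space $S$, we write $Pf(x)=\int f(y)P(x,dy)$. With probability $1-P1(x)$ the chain *dies*, meaning that it moves to a state $\dagger\notin S$. All functions on $S$ are extended by zero at $\dagger$. The lifetime $\zeta$ is the first time the chain is at $\dagger$.

**Stopping with running costs.** Our corrections create running costs, so we allow them from the start and minimize cost.

**Definition 1 (Instance).** An instance $(P,c,r)$ consists of a sub-Markov kernel with $\sup_x\mathbb E_x\zeta<\infty$, a stopping cost $c\ge0$ and a running cost $r\ge0$, both bounded and measurable. Put

$$R_t=\sum_{s<t}r(X_s),\qquad Y_t=R_t+c(X_t).$$

The value is $W(x)=\inf_\tau\mathbb E_xY_\tau$, over stopping times $\tau\le\zeta$.

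The value is the unique bounded solution of the Bellman equation $W=\min\{c,\ r+PW\}$ (Lemma 1).

The problem of Sec. 1.1 is an instance with $W=1-V$ and $\zeta\le T+1$. Take $c=1-z$, and take $r=0$ before date $T$. At date $T$, set $r=c$ and let the chain die at the next step.

**Definition 2 (Subsolution).** A bounded measurable function $L$ is a subsolution if $L\le c$ and $L\le r+PL$.

Every subsolution is at most $W$. Subtracting a nonnegative constant from a subsolution gives another subsolution.

**The prophet value.** Suppose $c,r\le1$. A decision maker who sees the whole path pays, from time $t$ on,

$$m_t=\min_{t\le s\le\zeta}Y_s-R_t\in[0,1].$$

The prophet value is $\pi(x)=\mathbb E_xm_0$. For $t<\zeta$ we have $m_t=\min\{c(X_t),\,r(X_t)+m_{t+1}\}$. Hence $\pi\le c$, and

$$u(x):=(r+P\pi-\pi)(x)=\mathbb E_x\big(r(x)+m_1-c(x)\big)_+\in[0,2].\tag{1}$$

So $\pi$ is a subsolution, and one simulated path gives an unbiased estimate of it.

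## 3 Simulation as Contamination

This section interprets our correction in terms of contamination. We first consider a general contaminated kernel and then specialize to a simulated path.

### 3.1 Stopping with a Contaminated Kernel

Following Liao et al. (2025), suppose that we wish to learn about $P$ but work with $P_\alpha=(1-\alpha)P+\alpha P'$. Contamination changes the continuation term of the Bellman equation, evaluated at $W$, by $\alpha(P'-P)W$.

Given a pilot estimate $L$ of $W$, we subtract the estimated effect $\alpha(P'-P)L$ from the running cost. The continuation term becomes

$$r-\alpha(P'-P)L+P_\alpha W=r+PW+\alpha(P'-P)(W-L).$$

The remaining perturbation is the product of the contamination and the pilot error. If $L=W$, it vanishes for every $\alpha$.

### 3.2 Application: A Simulated Path as a Contaminated Model

A simulated path is the case $\alpha=1$, with $P'$ sending each $X_s$ to $X_{s+1}$ with certainty. Solving this contaminated model without correction gives $m_0$, so the bias of the plug-in estimate is $\pi-W$.

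With the correction, the cost of stopping at time $t$ is

$$\sum_{s<t}\big[r(X_s)+PL(X_s)-L(X_{s+1})\big]+c(X_t)
=L(X_0)+\sum_{s<t}(r+PL-L)(X_s)+(c-L)(X_t).\tag{2}$$

The left side is the martingale penalty of Rogers (2002) and Haugh & Kogan (2004). The right side shows that, when $L$ is a subsolution, the corrected problem again has nonnegative costs. We can therefore rescale it and correct it again.

## 4 A Debiased Estimator and Its Properties

We first study the correction with exact expectations (Sec. 4.1), and then replace expectations by simulation (Sec. 4.2). Sec. 4.3 removes the dependence on the horizon, and Sec. 4.4 assembles the estimator.

### 4.1 A Debiased Surrogate for the Value

Let $L$ be a subsolution with $W-L\le\delta$, where $\delta>0$. Guided by (2), define the *residual instance*

$$\Big(P,\ \frac{c-L}{\delta},\ \frac{r+PL-L}{\delta}\Big).\tag{3}$$

**Theorem 1 (Analysis of Bias).**

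1. *The residual instance has value $(W-L)/\delta\le1$. A function $L'$ is a subsolution of it if and only if $L+\delta L'$ is a subsolution of the original instance.*
2. *Let $\pi'$ be the prophet value of the residual instance after both costs are capped at one. Then the surrogate $\widetilde L=L+\delta\pi'$ is a subsolution, and $W-\widetilde L\le\frac34\delta$.*

The proof is in App. B.1. If $W\le1$ and we start from $L=0$, then $k$ corrections leave a bias of at most $(3/4)^k$. Thus $O(\log(1/\varepsilon))$ levels of nesting suffice, compared with $O(1/\varepsilon)$ for the series of Chen & Goldberg (2018).

### 4.2 The Estimator

The costs in (3) can only be estimated. We therefore distinguish two kinds of access.

**Definition 3 (Access).** Let $H\ge1$.

- An instance is *observed with horizon $H$* if $c,r\le1$, $\sup_x\mathbb E_x\zeta\le H$, and a call at $x$ returns $c(x)$, $r(x)$ and a draw of the next state.
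- An instance is *noisy with horizon $H$* if $W\le1$, $P1\le1-1/H$, and a call at $x$ returns a draw of the next state and unbiased estimates of $c(x)$ and $r(x)$, each with variance at most one.

Every call uses fresh randomness.

**Definition 4 (Solver).** Let $\delta\in(0,1)$. A *$\delta$-solver* is a randomized procedure that, on input $x$, returns a number $\widehat L(x)$ with variance at most one and mean $L(x)$, where $L$ is a subsolution and $L\ge W-\delta$. Its *cost* is the supremum over $x$ of the expected number of calls, arithmetic operations and coin tosses.

We require the mean to be an *exact* subsolution. This is what allows a crude solver to serve as the pilot for a much more accurate one.

For $K\ge1$, we write $Q(H,\delta)\le K$ if one explicit procedure, depending only on $H$ and $\delta$, is a $\delta$-solver of cost at most $K$ for every noisy instance with horizon $H$.

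**Theorem 2 (Errors Multiply).** *For $\delta_1,\delta_2\in(0,1)$,*

$$Q(H,\delta_1\delta_2)\le C\delta_1^{-2}\,Q(H,\delta_1)\,Q(H,\delta_2).$$

**Theorem 3 (Removing the Noise).** *Suppose one procedure is a $\delta$-solver of cost $K\ge1$ for every observed instance with horizon $H$. Then, for $0<\eta<1-\delta$,*

$$Q(H,\delta+\eta)\le CH^2\eta^{-2}K.$$

The proofs are in Apps. B.2 and B.3.

By Lemma 2, returning $m_0$ is a $\frac34$-solver of cost $CH$ for observed instances. Theorem 3 then gives $Q(H,\frac78)\le CH^3$. Repeated use of Theorem 2 with $\delta_1=\frac78$ gives

$$Q\big(H,(\tfrac78)^k\big)\le(CH^3)^k.\tag{4}$$

This bound is already quasi-polynomial. Its weakness is that every correction pays for the full horizon.

### 4.3 Shortening the Horizon

A stopping opportunity can be skipped if an equally good one is almost certain to follow. We use this to select a few dates along each path.

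Fix an observed instance and an integer $N$. At each visit to a state $x\in S$, run the following *test*. Simulate $N$ independent paths from $x$. For each path, toss a coin with heads probability $\frac12(r(x)+m_1-c(x))_+$. The visit is a *checkpoint* if at least one coin shows heads.

We will show that stopping only at checkpoints loses little, and that few checkpoints occur before it is time to stop. Write

$$q(\delta)=Q(8\delta^{-3},\delta).$$

**Theorem 4 (Horizon Reduction).** *For $\delta\in(0,1)$, one procedure is a $\delta$-solver of cost at most $CH^2\delta^{-2}q(\delta/8)$ for every observed instance with horizon $H$.*

The proof is in App. B.4. The horizon now appears only as a polynomial factor in front of a quantity that depends on the accuracy alone. Applying Theorem 4 with $\delta/2$ and Theorem 3 with $\eta=\delta/2$ gives

$$Q(H,\delta)\le CH^4\delta^{-4}\,q(\delta/16).\tag{5}$$

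### 4.4 Sample Complexity

Let $\delta_k=2^{-8-2^k}$, so that $\sqrt{\delta_k}/16=\delta_{k-1}$. The level-$k$ procedure is a $\delta_k$-solver for noisy instances with horizon $8\delta_k^{-3}$. Level $0$ is given by (4).

> **Algorithm 1: Recursive debiasing at level $k\ge1$.**
>
> 1. Average out the noise, pass to checkpoints, and run level $k-1$. By (5), this is a $\sqrt{\delta_k}$-solver $\widehat L_1$.
> 2. Use $\widehat L_1$ to simulate the residual instance (3).
> 3. Apply step 1 to the residual instance, obtaining $\widehat L_2$.
> 4. Return the average of two independent runs of $\widehat L_1+\sqrt{\delta_k}\,\widehat L_2$.

**Theorem 5 (Almost Polynomial Complexity).** *Consider the problem of Sec. 1.1, and let $0<\varepsilon\le\frac14$ and $p\in(0,1)$.*

1. ***Value.** There is an algorithm that, given a state $x$, returns $\widehat V$ with $\mathbb P(|\widehat V-V(x)|>\varepsilon)\le p$. Its number of simulator calls and operations is at most*
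$$T^2\log(2/p)\,(1/\varepsilon)^{C\log\log(1/\varepsilon)}.$$
2. ***Stopping rule.** There is a randomized stopping rule with expected payoff at least $V(X_0)-\varepsilon$. At each date, its number of calls and operations is at most*
$$T^2\log(2T)\,(1/\varepsilon)^{C\log\log(1/\varepsilon)}.$$
3. ***Unbounded payoffs.** Suppose instead that $z\ge0$ and $\mathbb E\max_tz(X_t)^2\le B^2$ for a known $B$. Then $V(X_0)$ can be estimated to within $\varepsilon B$, with probability at least $1-p$, at the cost given in part 1.*

The proof is in App. B.5. None of the bounds depends on the dimension, apart from the work inside a simulator call.

## 5 Conclusion

We have shown that general optimal stopping problems can be solved by simulation at a cost that is quadratic in the horizon and almost polynomial in the inverse accuracy. The method subtracts the first-order effect of replacing the model by a simulated path, and treats the remaining bias as a new stopping problem. Shortening the horizon before each correction keeps the recursion cheap.

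Two limitations remain. The recursion has about $\log\log(1/\varepsilon)$ levels, each contributing a polynomial factor, and we do not know whether a fully polynomial algorithm exists. The constants are also very large, so the result is a complexity bound and not a practical pricing method.

## A Technical Lemmas

The first lemma is classical. We include the proof because we apply it to filtrations that contain auxiliary simulations.

**Lemma 1.** *Let $(\mathcal F_t)$ be any filtration for which $X$ is Markov with kernel $P$. For every bounded measurable $L$ and every stopping time $\tau\le\zeta$,*

$$\mathbb E_x[R_\tau+L(X_\tau)]=L(x)+\mathbb E_x\sum_{s<\tau}(r+PL-L)(X_s).\tag{6}$$

*The value $W$ does not depend on the choice of such a filtration. It is the unique bounded solution of the Bellman equation, and it dominates every subsolution. The first time at which $W=c$ is optimal.*

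*Proof.* Write $L(X_\tau)-L(X_0)$ as a telescoping sum and condition the $s$-th term on $\mathcal F_s$. Since $\mathbb E_x\zeta<\infty$, sums and expectations can be exchanged, which gives (6).

The map $\mathcal Bf=\min\{c,r+Pf\}$ satisfies $|\mathcal B^kf-\mathcal B^kg|\le P^k|f-g|$. Also $P^k1(x)=\mathbb P_x(\zeta>k)\le\sup_y\mathbb E_y\zeta/k$. Hence some power of $\mathcal B$ is a contraction, and $\mathcal B$ has a unique bounded fixed point $w$.

By (6), every subsolution $L$ satisfies $L(x)\le\mathbb E_xY_\tau$ for all $\tau$. The function $w$ is a subsolution, and for it equality holds when $\tau$ is the first time at which $w=c$. Thus $w=W$. ∎

**Lemma 2.**

1. *If $W\le1$, then capping $c$ and $r$ at one leaves $W$ unchanged. Subsolutions of the capped instance are subsolutions of the original one.*
2. *If $c,r\le1$, then $W-\pi\le\frac34$.*

*Proof.* Since $PW\ge0$,

$$\min\{c\wedge1,\ r\wedge1+PW\}=\min\{c,\ r+PW,\ 1\}=W.$$

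So $W$ solves the capped Bellman equation. The claim about subsolutions holds because capping lowers costs.

For part 2, let $\tau$ be the first $s$ with $Y_s\le\frac12$ or $R_s+r(X_s)>\frac12$. Then $\tau\le\zeta$ and $R_\tau\le\frac12$, so $Y_\tau\le\frac32$. If $Y_\tau>\frac12$, then $Y_s>\frac12$ for every $s$, and so $m_0>\frac12$. By Markov's inequality,

$$W\le\tfrac12+\mathbb P(m_0>\tfrac12)\le\tfrac12+2\pi.$$

Averaging this inequality with $W\le1$ gives $W\le\frac34+\pi$. ∎

We also use two elementary facts about solvers. First, suppose a procedure has expected cost $K$, and each of its calls is answered by a subroutine whose conditional expected cost is at most $K'\ge1$. Then the total expected cost is at most $KK'$. Second, when $W\le1$, the mean of any solver lies in $[-1,1]$.

## B Proofs

### B.1 Proof of Theorem 1

The costs in (3) are nonnegative because $L$ is a subsolution. Subtracting $L$ from the Bellman equation gives

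$$W-L=\min\{c-L,\ (r+PL-L)+P(W-L)\}.$$

By uniqueness, the residual instance has value $W'=(W-L)/\delta$. The two inequalities that define a subsolution $L'$ of (3) rearrange to

$$L+\delta L'\le c,\qquad L+\delta L'\le r+P(L+\delta L').$$

This proves part 1.

By (1) and Lemma 2, $\pi'$ is a subsolution of (3) and $W'-\pi'\le\frac34$. Part 2 now follows from part 1. ∎

### B.2 Proof of Theorem 2

Let $\widehat L_1$ be a $\delta_1$-solver with mean $L_1$, and form the residual instance (3) from $L_1$ and $\delta_1$. It has the same kernel, and its value is at most one.

To estimate its costs at $x$, draw a next state $X_1$ and compute

$$\widehat c(x)-\widehat L_1(x),\qquad \widehat r(x)+\widehat L_1(X_1)-\widehat L_1(x).$$

Use separate calls for each term and for the draw of $X_1$, and set $\widehat L_1(\dagger)=0$. These estimates are unbiased for $c-L_1$ and $r+PL_1-L_1$. Their variances are at most $2$ and $4$, because $|L_1|\le1$.

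Average $\lceil4\delta_1^{-2}\rceil$ copies and divide by $\delta_1$. This simulates one call to the residual instance, as a noisy instance with horizon $H$, at cost $C\delta_1^{-2}Q(H,\delta_1)$.

Run a $\delta_2$-solver $\widehat L_2$ on this instance, and let $L_2$ be its mean. By Theorem 1, $L_1+\delta_1L_2$ is a subsolution within $\delta_1\delta_2$ of $W$. With independent runs, $\widehat L_1+\delta_1\widehat L_2$ has this mean and variance at most two. Averaging two copies gives the required solver. ∎

### B.3 Proof of Theorem 3

Take a noisy instance with horizon $H$, and let $\beta=\eta/(3H)$. At a state $x$, average $\lceil\beta^{-2}\rceil$ estimates of each cost and project the two averages onto $[0,1]$. Call the results $a$ and $b$. Projection is $1$-Lipschitz, so

$$\mathbb E|a-c(x)\wedge1|\le\beta,\qquad\mathbb E|b-r(x)\wedge1|\le\beta.\tag{7}$$

Define an instance with states $(x,a,b)$, stopping cost $a$ and running cost $b$. A transition moves $x$ according to $P$ and draws fresh $(a,b)$ at the new state. This instance is observed with horizon $H$, and one call to it costs $C\beta^{-2}$. Let $\widetilde W$ be its value and $\widetilde L$ the mean of the given $\delta$-solver. Write $\overline L(x)=\mathbb E\widetilde L(x,a,b)$, with $(a,b)$ drawn at $x$.

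**Step 1. Accuracy.** By (7), the expected cost of any stopping time in the new instance is within $2\beta H$ of its expected cost in the capped original instance. Lemmas 1 and 2 give $\mathbb E\widetilde W(x,a,b)\ge W(x)-2\beta H$. Hence $\overline L\ge W-\delta-2\beta H$.

**Step 2. Exactness.** Averaging the subsolution inequalities for $\widetilde L$ and using (7) gives

$$\overline L\le c+\beta,\qquad\overline L\le r+\beta+P\overline L.$$

Put $L=\overline L-\beta H$. Then $L\le c$, and

$$r+PL-L=(r+P\overline L-\overline L)+\beta H(1-P1)\ge-\beta+\beta=0.$$

So $L$ is a subsolution. By Step 1, $L\ge W-\delta-\eta$.

**Step 3. The solver.** Draw $(a,b)$ at $x$, run the given solver at $(x,a,b)$, and subtract $\beta H$. The output has mean $L(x)$ and variance at most two. Average two copies. ∎

### B.4 Proof of Theorem 4

Set $N=\lceil128\delta^{-2}\rceil$ and $\gamma=2^{-12}\delta^3$. Let $\mathcal F_s$ contain the states and test outcomes up to time $s$. Given $X_s$, the test at time $s$ is independent of the future of the chain.

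By (1), a visit to $x$ is a checkpoint with probability $\kappa(x)=1-(1-u(x)/2)^N$. The union bound gives the first inequality below. The second holds because $\kappa$ is at least the probability of exactly one head:

$$\kappa\le\frac{Nu}{2},\qquad(1-\kappa)\,u\le\frac{2\kappa}{N}.\tag{8}$$

**Step 1. The cost of reaching a checkpoint.** Let $\sigma$ be the first checkpoint at a time $\ge0$, or $\zeta$ if there is none. By (8),

$$\mathbb E_x\sum_{s<\sigma}u(X_s)=\sum_s\mathbb E_x\big[\mathbf 1\{s\le\sigma\}\,((1-\kappa)u)(X_s)\big]\le\frac2N\sum_s\mathbb P_x(\sigma=s)\le1.$$

Applying (6) with $L=\pi\in[0,1]$ gives $\mathbb E_xR_\sigma\le2$.

Next, $R_\sigma^2\le2\sum_{s<\sigma}r(X_s)(R_\sigma-R_s)$. On $\{s<\sigma\}$ we have $\mathbb E[R_\sigma-R_s\mid\mathcal F_s]\le1+2$. Therefore

$$\mathbb E_xR_\sigma\le2,\qquad\mathbb E_xR_\sigma^2\le12.\tag{9}$$

Running the chain to a checkpoint takes at most $H$ tests in expectation. Each test has expected cost $CNH$, so the total is at most $CH^2\delta^{-2}$.

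**Step 2. Waiting for a checkpoint is almost free.** We show that from every $x$ there is a stopping time $\tau$, always equal to a checkpoint or to $\zeta$, with

$$\mathbb E_xY_\tau\le c(x)+\delta/2.\tag{10}$$

Let $\theta=c(x)+\delta/4$. Let $\tau$ be the first checkpoint $s$ at which $Y_s\le\theta$ or $R_s>\theta$, and let $\tau=\zeta$ if there is none. Let $\nu$ be the first $s\le\zeta$ with $R_s>\theta$, with $\nu=\infty$ if there is none. Define the failure event $F=\{\nu\le\tau\}$.

Outside $F$ we have $Y_\tau\le\theta$; when $\tau=\zeta$ this uses $Y_\zeta=R_\zeta$. On $F$ we have $R_\nu\le\theta+1$, and $\tau$ is the first checkpoint from time $\nu$ on, or $\zeta$. The event $F$ is decided before the test at time $\nu$. By (9) and $c\le1$,

$$\mathbb E_xY_\tau\le\theta+4\,\mathbb P_x(F).$$

To bound $\mathbb P_x(F)$, consider the nondecreasing sequence $M_s=\min_{s\le t\le\zeta}Y_t=R_s+m_s$. For $s<\zeta$,

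$$M_{s+1}-M_s=\big(r(X_s)+m_{s+1}-c(X_s)\big)_+.$$

This increment has conditional mean $u(X_s)$ given $\mathcal F_s$, and it is positive only if $M_s=Y_s$.

We have $M_0\le\theta-\delta/4$, and on $F$ we have $M_\nu>\theta$. So on $F$ the increments made from levels $M_s\le\theta$ add up to at least $\delta/4$, and they occur at times $s<\nu\le\tau$. Hence

$$\frac\delta4\,\mathbf 1_F\le\sum_s\mathbf 1\{s<\tau,\ Y_s\le\theta\}\,(M_{s+1}-M_s).$$

Let $A_s=\{s\le\tau,\ s<\zeta,\ Y_s\le\theta\}$. This event is decided before the test at time $s$. On $A_s$, a checkpoint at $s$ means $\tau=s$, and its absence means $s<\tau$. Taking expectations and using (8),

$$\frac\delta4\,\mathbb P_x(F)\le\sum_s\mathbb E_x\big[\mathbf 1_{A_s}((1-\kappa)u)(X_s)\big]\le\frac2N\sum_s\mathbb E_x\big[\mathbf 1_{A_s}\kappa(X_s)\big]\le\frac2N.$$

Thus $4\,\mathbb P_x(F)\le32/(N\delta)\le\delta/4$, which proves (10).

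**Step 3. Lifting from checkpoints.** For bounded $f$, define

$$\Lambda f(x)=\mathbb E_x[R_\sigma+f(X_\sigma)],\qquad\Gamma f=r+P\Lambda f.$$

Conditioning on the first test gives $\Lambda f=\kappa f+(1-\kappa)\Gamma f$. We claim:

$$\text{if }f\le c\text{ and }f\le\Gamma f,\text{ then }\Lambda f-\delta/2\text{ is a subsolution.}\tag{11}$$

First, $f\le\Gamma f$ gives $\Lambda f\le\Gamma f=r+P\Lambda f$. This inequality is preserved when a nonnegative constant is subtracted from $\Lambda f$.

Second, define $Z_s=R_s+f(X_s)$ if $s$ is a checkpoint or $s=\zeta$, and $Z_s=R_s+\Gamma f(X_s)$ otherwise. Then $\mathbb E_xZ_0=\Lambda f(x)$, and for $s<\zeta$,

$$\mathbb E[Z_{s+1}\mid\mathcal F_s]=R_s+\Gamma f(X_s)\ge Z_s.$$

The process is dominated by $\zeta$ plus a constant, so optional stopping applies. For the time $\tau$ of Step 2,

$$\Lambda f(x)\le\mathbb E_xZ_\tau\le\mathbb E_xY_\tau\le c(x)+\delta/2.$$

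This proves (11).

**Step 4. The short instance.** Define an instance $(P',c',r')$ on $S$ with $c'=(1+c)/2$. A transition from $x$ works as follows.

- With probability $\gamma$, the chain is *deleted*: it dies at no cost.
- Otherwise, run the original chain from $x$ until time $\sigma^+$, the first checkpoint at a positive time, or $\zeta$ if there is none. Move to $X_{\sigma^+}$ and pay $\frac12(R_{\sigma^+}+\mathbf 1\{X_{\sigma^+}=\dagger\})$.

Let $r'(x)$ be the expected payment. We have $P'1\le1-\gamma$, and the value satisfies $W'\le c'\le1$. By (9), the payment has second moment at most $6$, so the average of six payments has variance at most one.

This is therefore a noisy instance with horizon $1/\gamma=8(\delta/8)^{-3}$. By Step 1, one call to it costs $CH^2\delta^{-2}$. If $f=2g-1$ on $S$, the construction gives

$$2(r'+P'g)=(1-\gamma)(1+\Gamma f).\tag{12}$$

**Step 5. Deletion has a small effect.** We show that

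$$2W'-1\ge W-\delta/4.\tag{13}$$

Run an optimal rule for the short instance inside the original chain, adding the deletion coins to the filtration. Let $\tau$ be the original time at which the rule stops, the chain is deleted, or the original chain dies. Let $D$ be the event of deletion. Then

$$2W'(x)=\mathbb E_x\big[R_\tau+(1+c(X_\tau))\mathbf 1_{D^c}\big]\ge1+W(x)-2\,\mathbb P_x(D).$$

The equality also shows $\mathbb E_xR_\tau\le2$. By (6) with $L=\pi$, it follows that $\mathbb E_x\sum_{s<\tau}u(X_s)\le3$.

Deletion coins are tossed only at time $0$ and at checkpoints $s\le\tau$. The event $\{s\le\tau\}$ is decided before the test at time $s$. Using (8) for $s<\tau$ and $\kappa\le1$ for $s=\tau$,

$$\mathbb P_x(D)\le\gamma\Big(1+\mathbb E_x\sum_{s\le\tau}\kappa(X_s)\Big)\le\gamma\Big(2+\frac{3N}2\Big)\le2\gamma N\le\frac\delta8.$$

The last inequality uses $N\le256\delta^{-2}$. This proves (13).

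**Step 6. The solver.** Run a $(\delta/8)$-solver $\widehat g$ on the short instance. Let $g$ be its mean, and put $f=2g-1$ on $S$. By (13), $f\ge W-\delta/2>-1$.

Since $g$ is a subsolution, $f\le c$, and (12) gives

$$0<1+f\le(1-\gamma)(1+\Gamma f).$$

Hence $f\le\Gamma f$. By (11), $L=\Lambda f-\delta/2$ is a subsolution of the original instance. By (6), $\Lambda W\ge W$, so

$$L\ge\Lambda W-\delta\ge W-\delta.$$

To estimate $L(x)$, run the chain to time $\sigma$ and return

$$R_\sigma+\big(2\widehat g(X_\sigma)-1\big)\mathbf 1\{X_\sigma\ne\dagger\}-\delta/2.$$

This is unbiased. By (9) and $|f|\le1$, its variance is at most $2\cdot12+2\cdot5=34$. Averaging $34$ copies gives a $\delta$-solver of cost $CH^2\delta^{-2}q(\delta/8)$. ∎

### B.5 Proof of Theorem 5

**Step 1. Solving the recursion.** Apply Theorem 2 with $\delta_1=\delta_2=\sqrt\delta$, and then (5) with $H=8\delta^{-3}$:

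$$q(\delta)\le C\delta^{-1}Q(8\delta^{-3},\sqrt\delta)^2\le C\delta^{-29}\,q(\sqrt\delta/16)^2.$$

Let $a_k$ be the logarithm of the resulting bound on $q(\delta_k)$. By (4), $a_0$ is an absolute constant. The recursion gives

$$a_k\le2a_{k-1}+29\cdot2^k+C.$$

Dividing by $2^k$ and summing yields $a_k\le(29k+C)2^k$.

**Step 2. Estimating the value.** Take $k=\lceil\log\log(1/\varepsilon)\rceil$ and $\delta=8\delta_k$. Then $\varepsilon^2/32\le\delta\le\varepsilon/32$, and

$$q(\delta_k)\le(1/\varepsilon)^{2(29k+C)}.$$

The original problem is an observed instance with horizon $T+1$. By Theorem 4, it has a $\delta$-solver of cost $T^2(1/\varepsilon)^{C\log\log(1/\varepsilon)}$.

Average $\lceil40\varepsilon^{-2}\rceil$ outputs. By Chebyshev's inequality, the result is within $\varepsilon$ of $W(x)=1-V(x)$ with probability at least $9/10$. Abort and return zero if the work exceeds ten times the bound on its expectation, which happens with probability at most $1/10$. Take the median of $O(\log(2/p))$ independent repetitions and subtract it from one. This proves part 1.

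**Step 3. The stopping rule.** At each date $t<T$, compute an estimate $\widehat V_t$ of $V(X_t)$ with accuracy $\varepsilon/4$ and failure probability $\varepsilon/(2T)$. Let $\tau$ be the first such date with $z(X_t)\ge\widehat V_t-\varepsilon/4$, and let $\tau=T$ if there is none. Let $\tau^*$ be the first date with $z(X_t)=V(X_t)$.

With probability at least $1-\varepsilon/2$, all the estimates are accurate. On that event, $\tau\le\tau^*$ and $z(X_\tau)\ge V(X_\tau)-\varepsilon/2$. By (6), $\mathbb EV(X_{\tau\wedge\tau^*})=V(X_0)$. Since $0\le V\le1$ and $z\ge0$, we obtain $\mathbb Ez(X_\tau)\ge V(X_0)-\varepsilon$. This proves part 2.

**Step 4. Unbounded payoffs.** Cap the payoffs at $B/\varepsilon$. Since $(y-K)_+\le y^2/(4K)$ for $K>0$, the value falls by at most $\varepsilon B/4$. Rescale the capped payoffs to $[0,1]$ and apply part 1 with accuracy $\varepsilon^2/2$. The total error is at most $\varepsilon B/4+\varepsilon B/2$. This proves part 3. ∎

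## C Related Work

**Simulation methods with general guarantees.** The closest work is Chen & Goldberg (2018). They use the same access model, apply the prophet value repeatedly, and note the connection with network flows. Our iteration restarts the prophet at every state and caps the residual costs at the current error, which gives geometric convergence.

Random trees (Broadie & Glasserman, 1997) and sparse sampling (Kearns et al., 2002) have cost exponential in the horizon. For general control problems, Kearns et al. show that this is unavoidable. Multilevel methods improve the dependence on $\varepsilon$, but their bounds deteriorate exponentially with the horizon or effective horizon (Zhou et al., 2023; Syed & Wang, 2023; Beck et al., 2023). First-order methods for multistage programs (Zhang & Jaillet, 2025) avoid this, at the price of a nesting depth that grows polynomially in $1/\varepsilon$.

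**Duality and iterative improvement.** The penalty in (2) is due to Davis & Karatzas (1994), Rogers (2002) and Haugh & Kogan (2004). Andersen & Broadie (2004) estimate it by nested simulation. Chen & Glasserman (2007) iterate dual bounds, and Kolodko & Schoenmakers (2006) iterate stopping rules. Their general guarantees give exactness after a number of iterations that grows with $T$. Part 2 of Lemma 2 is a crude version, with running costs, of the prophet inequalities of Hill & Kertz (1983).

**Debiasing and scaling.** Subtracting the first-order effect of a contamination also appears in Liao et al. (2025). Their contamination is small and they correct once, whereas ours is total and we correct recursively. Solving a rescaled residual problem is familiar from scaling algorithms for flows (Edmonds & Karp, 1972). Sidford et al. (2018) use a related scheme, with a one-sided Bellman inequality as the invariant, for finite decision processes. Inequality (8) is in the spirit of the sampling argument of Clarkson (1995). To our knowledge, the horizon-free contraction of Theorem 1, the checkpoint reduction of Theorem 4, and the bound of Theorem 5 are new.
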